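\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\sc Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}

\title{A geometric characterization of the $P$-convex subsets of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Malgrange, $P(D)$ is surjective on $C^\infty(X)$ if and only if the open set $X$ is $P$-convex. H\"ormander described the $P$-convex subsets of the plane geometrically. We do the same in $\R^3$, for every polynomial $P$ and every open set $X$. The description consists of a minimum principle for the boundary distance and a homological condition on the flat parts of the boundary. The latter involves only finitely many normal directions, and it is the only place where the lower order terms of $P$ enter.
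\end{abstract}

\maketitle

\section{Introduction}

Malgrange \cite{Ma} proved that a constant coefficient operator $P(D)$ is surjective on $C^\infty(X)$, $X\subset\R^d$ open, precisely when $X$ is $P$-convex for supports. This means that for every compact $K\subset X$ the supports of all $u\in\mathcal E'(X)$ with $\supp P(-D)u\subset K$ lie in one compact subset of $X$. We simply say \emph{$P$-convex}. The condition is analytic, and one would like to read it off from the shape of $X$.

For $d=2$ this was achieved by H\"ormander \cite[Theorem 10.8.3]{H}, and Kalmes' proof \cite{K1} of Tr\`eves' conjecture rests on that description. For $d\geq3$ characterizations are known for special classes of operators. These include operators acting elliptically along a subspace \cite{Na}, the wave operator \cite{P2}, operators with a single characteristic direction \cite{K2}, and a class containing all semi-elliptic operators \cite{CK}. Persson \cite{P1} treated operators of principal type in $\R^3$ for sets with $C^2$ boundary; see also Tintarev \cite{Ti}. We refer to \cite{CK} for a recent account of the problem. Here we solve it for $d=3$, without assumptions on $P$ or $X$. We do not treat $d\geq4$.

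Let $P\in\C[\xi_1,\xi_2,\xi_3]$ have degree $m\geq1$ and principal part $P_m$, and let $Z=\{N\in S^2;\,P_m(N)=0\}$. The \emph{characteristic curve} is the complex projective curve $P_m=0$, taken without multiplicities. We call $N\in Z$ \emph{regular} if near $N$ this curve is smooth and real, and is either a line or has no inflection at $N$. The other points of $Z$ are \emph{exceptional}; they are finite in number. Put $Y=\R^3\setminus X$ and $d_X=\dist(\cdot,Y)$. We say that $d_X$ satisfies the \emph{minimum principle} in a surface if its minimum over each compact subset of the surface in $X$ is attained on the relative boundary of that subset. Our first condition is:

\begin{itemize}
\item[(M)] $d_X$ satisfies the minimum principle in every characteristic plane, and in every $C^2$ surface all of whose unit normals are regular points of $Z$.
\end{itemize}

For the second condition fix $N\in Z$ and linear coordinates in which $N=(0,0,1)$. A \emph{local factor} of $P$ at $N$ is a non-invertible divisor $Q$ of $\lambda^{-m}P(\lambda\theta_1,\lambda\theta_2,\lambda)$ in the ring $\C\{\theta_1,\theta_2,\lambda^{-1/k}\}$ of convergent power series, for some $k\geq 1$. For $\lambda=\infty$ the equation $Q=0$ defines some of the branches of the characteristic curve at $N$. We call $Q$ \emph{hyperbolic} if all these branches are smooth and real. Each of them then has a bicharacteristic direction $w\in N^\perp$, which is orthogonal to its tangent. Let $W(Q)$ be the set of these directions.

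For a plane $\Pi$ orthogonal to $N$ define the \emph{face}
\[E=\{p\in\Pi\cap Y;\ X\text{ contains all $y$ near $p$ with }\langle y-p,N\rangle<0\}.\]
Then $\Omega=(\Pi\cap X)\cup E$ is open in $\Pi$, and $E$ is closed in $\Omega$. A \emph{$w$-cut} is a class in $H_1(\Omega,\Omega\setminus E;\C)$ represented by a linear combination of segments lying on one line of direction $w$.

\begin{itemize}
\item[(C)] Let $N$ be exceptional, $Q$ a hyperbolic local factor at $N$, and $\Pi$ a plane orthogonal to $N$. Then no finite-dimensional subspace $V\neq0$ of $H_1(\Omega,\Omega\setminus E;\C)$ has, for every $w\in W(Q)$, a basis of $w$-cuts.
\end{itemize}

If $W(Q)=\{w\}$, this just says that every $w$-cut is zero.

\begin{theo}\label{main}
Let $P\in\C[\xi_1,\xi_2,\xi_3]$ be non-constant and $X\subset\R^3$ open. Then $P(D)$ is surjective on $C^\infty(X)$ if and only if {\rm(M)} and {\rm(C)} hold.
\end{theo}

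Multiplying $\lambda$ by a constant does not change the sets $W(Q)$, and each of them comes from a set of branches. So the following is immediate.

\begin{cor}
In three variables, $P(D)$ is surjective on $C^\infty(X)$ if and only if its transpose $P(-D)$ is. The polynomials with a given principal part define only finitely many notions of $P$-convexity. They all define the same one if the characteristic curve has just one branch at each real point.
\end{cor}

In general the lower order terms do matter, see Example \ref{ex1}.

Several ideas have classical sources. Our zero solutions refine those of \cite[Theorem 8.6.7]{H}, and characteristic cones appear as test surfaces in Persson's work. Lemma \ref{BA} constructs vector-valued functions of Baker--Akhiezer type, cf.\ \cite{Kr}. The role of irreducibility goes back to John \cite{J}. Section 5 is in the spirit of Kashiwara's second microlocalization, although no results of that theory are used.

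Section 2 studies functions on the zero set of a local factor. In Section 3 we construct zero solutions and show that (C) is necessary. Section 4 deals with (M) and reduces the problem to a flat face, which is analysed in Section 5. The proof is completed in Section 6.

A product of operators is surjective if and only if each factor is, and (M) and (C) do not see multiplicities. We therefore assume throughout that $P$ has no multiple factors. A \emph{zero solution} is a smooth solution of $P(-D)u=0$. All chains are polygonal.

\section{Local Factors and Their Ends}

Fix $N\in Z$ and coordinates $(x,t)\in\R^2\times\R$ with $t=-\langle\cdot,N\rangle+\text{const}$. Put $q(\theta)=\lambda^{-m}P(i\lambda\theta,i\lambda)$, $\theta\in\C^2$. Then $e^{\lambda(t+x\cdot\theta)}$ is a zero solution if $q(\theta)=0$. We choose the coordinates so that the $\theta_2$-axis is not tangent to any branch at $0$. We work in $|\theta_1|<r$, $\Re\lambda>R$, decreasing $r$ and increasing $R$ when necessary. \emph{Subexponential} means $O(\exp|\lambda|^\kappa)$ for some $\kappa<1$.

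By the preparation theorem, near $0$ the curve $q=0$ is a finite covering of the $\theta_1$-disc. Its branch points $\zeta_i(\lambda)$ are Puiseux series in $1/\lambda$ tending to $0$, and its topological type is constant for large $\lambda$. Hence its irreducible components define local factors which are monic polynomials in $\theta_2$. We call them \emph{prime}. Every local factor is divisible by a prime one.

Fix a small $\beta>0$ with $\zeta_i=O(|\lambda|^{-2\beta})$. Over the annulus $|\lambda|^{-3\beta/2}<|\theta_1|<r$ the curve splits into unramified cyclic coverings, its \emph{ends}. On an end
\[\theta_2=h(\theta_1)+O(|\lambda|^{-\beta_0}),\qquad h(\theta_1)=\tau\theta_1+\vartheta(\theta_1),\quad\vartheta(\theta_1)=o(\theta_1).\]
Here $h$ is the Puiseux series of a branch and $\beta_0>0$ does not depend on $\beta$. Differences of distinct roots $\theta_2$ are bounded below by a power of $1/|\lambda|$. We use $\theta_1$, with $\arg\theta_1\in\R$, as a coordinate on an end.

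Let $Q$ be prime and let $F$ be holomorphic on $Q=0$, with
\begin{equation}\label{growth}
|F|\leq C\exp(C|\lambda\theta_1|+|\lambda|^\kappa).
\end{equation}
We call $F$ \emph{small} (for $Q$) if there are $c,\varepsilon>0$ such that $|F|\leq e^{-c\lambda}$ for $|\theta_1|\leq\varepsilon$ and all large real $\lambda$. On each end define
\begin{gather*}
v_F(\theta_1,\lambda)=\Big(\limsup_{T\to\infty}T^{-1}\log|F(\theta_1,T\lambda)|\Big)^*,\\
v^0_F(\theta_1,\lambda)=\Big(\limsup_{s\to0+}s^{-1}v_F(s\theta_1,\lambda)\Big)^*
\end{gather*}
for $\Re\lambda>0$, where $*$ denotes upper regularization. Both functions are plurisubharmonic or $\equiv-\infty$. They are positively homogeneous of degree one in $\lambda$, and $v_F^0$ is so in $\theta_1$ as well.

\begin{lem}\label{connect}
If $v^0_F(\cdot,1)\equiv-\infty$ on one end of the prime factor $Q$, then $F$ is small.
\end{lem}

\pf A \emph{section} is a holomorphic function $\theta_1=\varphi(\lambda)=O(|\lambda|^{-\beta})$ on a right half-plane which avoids the branch points, together with a holomorphic choice of a root $\theta_2$ of $Q$. Along a section $F$ is subexponential. Say that it has \emph{type} $\leq-c$ there if $\limsup_{\lambda\to+\infty}\lambda^{-1}\log|F|\leq-c$. By the Phragm\'en--Lindel\"of theorem this is equivalent to
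\begin{equation}\label{PL}
|F|\leq C\exp(-c\Re\lambda+C|\lambda|^\kappa)
\end{equation}
on the half-plane, with constants uniform in bounded families. It is also equivalent to the vanishing for $t<c$ of the inverse Laplace transform of $e^{-\lambda^{\kappa'}}F$, where $\kappa<\kappa'<1$. So type $\leq-c$ passes to limits of bounded families of sections, and it persists under analytic continuation in a parameter, with the same $c$.

\emph{Step 1.} On the given end $v_F(\cdot,1)\leq C|\theta_1|$ is subharmonic in a uniformizing disc. If its value at the centre were $0$, its maxima over circles would be non-negative, and $v_F^0(\cdot,1)\not\equiv-\infty$ by Hartogs' lemma. Hence the value is negative, and $|F|\leq e^{-4c\lambda}$ on a small fixed circle for some $c>0$ and large real $\lambda$. By the three circles theorem, $F$ has type $\leq-c$ on all sections $s\lambda^{-\beta}$, $s\neq0$, in this end.

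\emph{Step 2.} Choose $s_0\neq0$ whose argument differs from those of the leading coefficients of all differences $\zeta_l-\zeta_i$. Suppose that, on some sheet, $F$ has type $\leq-c$ on $\zeta_i+s\lambda^{-\alpha}$ for all $s$ near $s_0$. For small $\Delta>0$, with $\alpha,\alpha\pm\Delta\geq\beta$, consider
\[\varphi_\sigma=\zeta_i+s\lambda^{-\alpha}\big(\sigma+(1-\sigma)\lambda^{-\Delta}\big)^{\pm1},\qquad0\leq\sigma\leq1 .\]
These are sections on a common half-plane. Indeed, $\varphi_\sigma=\zeta_l$ at a large $\lambda$ would force the order of $\zeta_l-\zeta_i$ to be within $\Delta$ of $\alpha$, and then the argument of its leading coefficient to be within $O(\Delta)$ of $\arg s$.

By the uniformity in \eqref{PL}, the type is $\leq-c$ for complex $\sigma$ near $1$. By continuation this holds for $0<\sigma\leq1$, and in the limit for $\sigma=0$. Thus $\alpha$ can be replaced by $\alpha\pm\Delta$, and by iteration moved freely in $[\beta,\infty)$. For large $\alpha$ we can also continue in $s$ around $0$.

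Consequently the set of sheets near $s_0\lambda^{-\beta}$ on which the type is $\leq-c$ is invariant under the loop which runs to $\zeta_i$ parallel to $s_0$, encircles it, and returns. For large real $\lambda$ these loops generate the monodromy group, which is transitive. So the type is $\leq-c$ on $s\lambda^{-\beta}$ for all sheets and, by continuation, all $s\neq0$.

\emph{Step 3.} It follows that the type is $\leq-c$ on the sections $s(1+\lambda/\Lambda)^{-\beta}$, where $|s|=\varepsilon$ and $\Lambda\geq1$. On them $|\lambda\theta_1|\leq\varepsilon\Lambda^\beta|\lambda|^{1-\beta}$. Using \eqref{growth} and the Phragm\'en--Lindel\"of theorem, and then putting $\lambda=\Lambda$, we get $\log|F|\leq-c\Lambda+C'\varepsilon\Lambda+o(\Lambda)$ on $|\theta_1|=2^{-\beta}\varepsilon$. Here $C'$ is independent of $\varepsilon$. Take $\varepsilon$ small and apply the maximum principle.\epf

Suppose now that $\tau$ is real on an end. A \emph{ray} $H$ of the end is a half-line $\arg\theta_1=\pi k$, $k\in\mathbb Z$. Its \emph{direction} is $\nu_H=(-1)^k(1,\tau)$, and its \emph{neighbours} $H_\pm$ are the rays with index $k\pm1$. The ray is \emph{real} if $h$ is real on it. All rays of the end are real if and only if the branch is smooth and real. The directions of the real rays of all ends are called the \emph{real directions} at $N$. Put
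\[a_H(F)=-\limsup_{\theta_1\to0\text{ on }H}|\theta_1|^{-1}\limsup_{\lambda\to+\infty}\lambda^{-1}\log|F| .\]
All functions to which we apply this satisfy
\begin{equation}\label{apriori}
v_F\leq C|\Re(\lambda\theta_1)|+C|\Re(\lambda\vartheta(\theta_1))| .
\end{equation}
Then
\begin{equation}\label{linear}
v^0_F=-a_H(F)\,|\Re(\lambda\theta_1)|\quad\text{for }|\arg\lambda+\arg\theta_1-\pi k|<\pi/2 .
\end{equation}
Indeed, regularization changes an upper limit only on a pluripolar set \cite{BT}, and a bound for a plurisubharmonic function valid almost everywhere on an open subset of $\R^2\subset\C^2$ holds at every point of it. So \eqref{linear} holds for $\theta_1\in H$, $\lambda>0$. Next, a subharmonic function on $\Re z>0$ which is homogeneous of degree one is convex. If it is $\leq C\Re z$, it is therefore a multiple of $\Re z$. Apply this first in $\lambda$ and then in $\theta_1$.

Convexity across the boundary between two such half-planes, together with Lemma \ref{connect}, gives:
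\begin{equation}\label{crit}
\text{if $a_H(F)+a_{H_+}(F)>0$ for one ray $H$, then $F$ is small.}
\end{equation}

\section{Zero Solutions with One-Sided Support}

\begin{lem}\label{contact}
Let $u$ be a zero solution in an open set, and let $M=\supp u\cap Y$ be compact and non-empty. Suppose $M$ has a neighbourhood $O$ such that $(O\cap\supp u)-\varepsilon N\subset X$ for all small $\varepsilon>0$. Then $X$ is not $P$-convex.
\end{lem}

\pf Take $\chi\in C_c^\infty(O)$ equal to $1$ near $M$. Then $P(-D)(\chi u)$ has compact support in $X$. The translates of $\chi u$ by $-\varepsilon N$ violate $P$-convexity.\epf

Let $h$ be a smooth real branch at $N$ and $\nu=(1,h'(0))$. For a real analytic $g$ with $g(0)=0$ put
\[\psi(\theta_1,x)=x_1\theta_1+x_2h(\theta_1)+g(\theta_1),\qquad L=\{x;\,x\cdot\nu+g'(0)=0\}.\]
Let $I\subset L$ be a compact segment on which $\partial_{\theta_1}^2\psi(0,x)>0$. For $x$ near $I$, the Morse lemma gives $\psi=\eta^2-f(x)$, with a holomorphic coordinate $\eta$ which is real for real $\theta_1$. The function $f$ is non-negative and vanishes exactly on $L$. We call $t=f(x)$ the \emph{front} of $\psi$. Its normal over $x$ is $(\theta_1,h(\theta_1),1)$, where $\theta_1$ is the critical point.

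Let $Q$ be a monic local factor having $h$ among its branches. Let $G$ be holomorphic and subexponential on the ends of $Q$ over $h$. Put
\[A(\theta_1,x,\lambda)=e^{\lambda g(\theta_1)}\sum e^{\lambda x\cdot\theta}\,G/\partial_{\theta_2}Q ,\]
where the sum runs over the roots $\theta_2$ on these ends. Then $A$ and its $x$-derivatives are subexponential multiples of $e^{\lambda\psi}$.

Fix a small $c>0$. Let $\hat u^+$ be the integral of $A\,d\theta_1$ from $\eta=-i\sqrt{c-f}$ to $\eta=i\sqrt{c-f}$, passing to the right of the disc $|\theta_1|<|\lambda|^{-\beta}$. Define $\hat u^-$ by passing to its left. Then $\hat u^0=\hat u^+-\hat u^-$ is the integral around the disc. For $\kappa<1$ close to $1$ and $*\in\{+,-,0\}$ put
\[u^*(x,t)=\int_{\Re\lambda=R+1}e^{\lambda t-\lambda^\kappa}\hat u^*(x,\lambda)\,d\lambda .\]

\begin{lem}\label{layer}
{\rm i)} The $u^*$ are zero solutions near $I\times\{0\}$ which vanish for $t<0$. Moreover $u^\pm=0$ if $t<f(x)$ and $\pm(x\cdot\nu+g'(0))\leq0$.

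{\rm ii)} Consider a sum of functions $u^+$ belonging to distinct branches of $Q$, with the same $\nu$ and $g$. If it vanishes near a point of $I\times\{0\}$, then there is $\delta>0$ such that, for all small $s>0$, each $G$ is $O(e^{-\delta s\lambda})$ at $\theta_1=s$ as $\lambda\to+\infty$. The same holds for $u^-$ with $\theta_1=-s$.
\end{lem}

\pf i) On the segment $\eta\in i\R$ the phase $\psi$ is real and $\leq-f$. If the critical point lies on the prescribed side of $0$, we use this segment, with a detour along the small circle if necessary. Otherwise we add the real segment from the critical point to the circle, on which $\psi\leq0$. On the circle $\lambda\psi=O(|\lambda|^{1-\beta})$. So $\hat u^\pm$ is subexponential, and in the first case so is $e^{\lambda f}\hat u^\pm$. This gives smoothness and the statements on supports.

The function $e^{\lambda t}A$ is a zero solution. Terms arising from differentiation of the end points contain the factor $e^{-c\lambda}$, so they do not contribute for $t<c$.

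ii) Let $(p,0)$ be the point, and let $\lambda$ be real. The sum of the $\hat u^+$ and its derivatives are $O(e^{-c'\lambda})$ near $p$ for some $c'>0$. Up to an error of this kind we may integrate over the segment $[s-i\rho,s+i\rho]$, with a fixed small $\rho$.

Let $b(\theta_1)$ be the sum of the functions $\lambda^{-l}\partial_{x_2}^lA$ at $x=p$. Multiply the integral at $x=p+(\xi,0)$ by $e^{-\lambda s\xi}$ and integrate over $|\xi|\leq\delta_1$, with $\delta_1$ small. This gives, with a smaller $c'$,
\[\int_{s-i\rho}^{s+i\rho}b(\theta_1)\,\frac{e^{\lambda\delta_1(\theta_1-s)}-e^{-\lambda\delta_1(\theta_1-s)}}{\theta_1-s}\,d\theta_1=O(e^{-c'\lambda}).\]
Shift the contour to $\Re\theta_1=s/2$ in the first term and to $\Re\theta_1=3s/2$ in the second. There $\Re\psi\leq Cs^2$, and the residue yields $b(s)=O(e^{-\delta_1s\lambda/3})$. This holds for every $l<\deg Q$. Solving the resulting Vandermonde system for the individual terms proves the claim. The case of $u^-$ is symmetric.\epf

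\begin{lem}\label{BA}
Let $Q$ be a monic hyperbolic factor with distinct branches $h_1,\dots,h_n$, and let $V$ be a finite-dimensional vector space. For each $j$ choose a basis of $V$, and attach a real number $a$ to each basis vector. Given $v_0\in V$, there is a $V$-valued holomorphic function $\Psi$ on $Q=0$ with these properties:
\begin{itemize}
\item[i)] $\Psi=v_0$ for $\theta_1=0$, and $\Psi$ is subexponential for $|\theta_1|\leq|\lambda|^{-\beta}$.
\item[ii)] On the ends over $h_j$, each coordinate of $\Psi$ in the $j$-th basis becomes subexponential when multiplied by the corresponding $e^{\lambda a\theta_1}$.
\end{itemize}
\end{lem}

\pf We seek $\Psi$ as a polynomial in $\theta_2$ of degree $<\deg Q$. This is a section of a trivial vector bundle over the convex set $|\theta_1|<r$, $\Re\lambda>R$. Put $z=\theta_1\lambda^\beta$. For $|z|\geq1/2$ we have $Q=\prod Q_j$, where $Q_j$ collects the roots near $h_j$. The isomorphism $\Psi\mapsto(\Psi\bmod Q_j)_j$, its inverse, and their derivatives with respect to $z$ and $\log\lambda$ are $O(|\lambda|^{C\beta})$ for $|z|\leq4$. Here $C$ is independent of $\beta$, because distinct $h_j$ differ by at least a power of $|\theta_1|$.

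We define a Hermitian metric on the bundle. For $|z|\leq1$ take a constant one. For $1\leq|z|\leq2$ pass by a cut-off function to the sum of the squared moduli of the coefficients of all $\Psi\bmod Q_j$, written in the $j$-th basis. For $|z|\geq2$ multiply each of these terms by $|e^{\chi(z)\lambda a\theta_1}|^2$, where $\chi=0$ near $|z|=2$ and $\chi=1$ for $|z|\geq3$.

The curvature vanishes outside $1\leq|z|\leq3$. For small $\beta$ it is $O(|\lambda|^{1-\beta})$ in the coordinates $(z,\log\lambda)$. The function $\phi=C_1|\lambda|^{1-\beta}(1+|z|^2)^{1/4}$ is plurisubharmonic and $O(|\lambda|^{1-\beta/2})$. For $|z|\leq3$ its Levi form in these coordinates is at least a fixed multiple of $\phi$. So for large $C_1$ the metric multiplied by $e^{-\phi}$ is Nakano semipositive.

For such a metric on a pseudoconvex set, every square integrable $\bar\partial$-closed $(0,1)$-form is $\bar\partial$ of a section which is square integrable with the additional weight $(1+|\theta_1|^2+|\lambda|^2)^{-2}$, see \cite{De}. Take $\chi_0(z)$ supported in $|z|<1$ and equal to $1$ near $0$. Solve $\bar\partial\Psi_1=z^{-1}v_0\bar\partial\chi_0$ and put $\Psi=\chi_0v_0-z\Psi_1$. The mean value inequality turns the $L^2$ estimate into the stated bounds.\epf

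\begin{prop}\label{necC}
Suppose {\rm(C)} fails for a face $E$ which has no non-empty compact relatively open subset. Then $X$ is not $P$-convex.
\end{prop}

\pf Let $\Pi=\{t=0\}$, and let $Q,V$ violate (C). We may take $Q$ prime. Let $h_j$ be its branches and $\nu_j=(1,h_j'(0))$. For each $j$ choose a basis of $V$ consisting of cuts on lines $x\cdot\nu_j=a$; this attaches numbers $a$ to the basis vectors.

Let $\gamma_j$ be the linear map from $V$ to $1$-chains which sends these basis vectors to representing chains on their lines. There are linear maps $c_j$ from $V$ to $2$-chains in $\Omega$, with $c_1=0$, such that $\gamma_j-\gamma_1=\partial c_j$ near $E$. We regard the $c_j$ as piecewise constant $V^*$-valued functions with compact support.

Near $p\in E$ write $\gamma_1=\partial b_1$ and put $b_j=b_1+c_j$. Since $\gamma_j=\partial b_j$, near $p$ we have
\[b_j(x)=\ell_j+m_j\,\mathbf 1_{\{x\cdot\nu_j>a\}},\qquad a=p\cdot\nu_j,\quad\ell_j,m_j\in V^* .\]
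Here $m_j$ vanishes on all vectors of the $j$-th basis attached to other lines. The $b_j$ are unique up to a common constant.

Take $\Psi$ from Lemma \ref{BA}; $v_0$ will be chosen below. Fix $C_2$ so large that $2C_2+x_2h_j''(0)>0$ on all our chains. For $\ell\in V^*$ let $u_j^*[\ell]$ be the functions of Lemma \ref{layer} for the branch $h_j$, with
\[g=C_2\theta_1^2-a\theta_1,\qquad G=e^{\lambda a\theta_1}\ell(\Psi).\]
For $\ell=m_j$ the function $G$ is subexponential, as required. The function $u_j^0[\ell]$ does not depend on $a$. It is a zero solution vanishing for $t<0$ for every $\ell$, since it only involves the small circle. The sum of the integrands over $j$ is holomorphic in the whole $\theta_1$-disc, so $\sum_ju^0_j[\ell]=0$. Hence the germ at $(p,0)$ of
\[u_p=\sum_j\big(u^0_j[\ell_j]+u^+_j[m_j]\big)\]
does not depend on the common constant.

By Lemma \ref{layer} i), the germ of $u_j^+[m_j]$ at $(p',0)$ is $0$ if $p'\cdot\nu_j<a$. It is that of $u_j^0[m_j]$ if $p'\cdot\nu_j>a$. Thus the germs $u_p$ fit together to a zero solution $u$ near $E$ which vanishes for $t<0$. Let $K$ be the set of points of $E$ in the support of some $\gamma_j$ or $c_j$. It is compact, it is non-empty because $V\neq0$, and $u=0$ near $E\setminus K$. Near $E$ we have $Y\subset\{t\leq0\}$. By Lemma \ref{contact} it remains to find a point of $E$ in $\supp u$.

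By hypothesis some $p\in K$ is a limit of points of $E\setminus K$. At $p$ some $m_j$ is non-zero, for otherwise the $c_j$ would be constant, hence zero, near $p$. The lines through $p$ with $m_j\neq0$ divide a neighbourhood of $p$ into sectors. One of them meets $E\setminus K$, and we normalize all $b_j$ to vanish there.

At the points of a side of this sector, the germ of $u$ is the sum of the $u_j^+[m_j]$ belonging to that line, or the sum of the $u_j^-[m_j]$. Pick such a $j$ with $m_j\neq0$, and choose $v_0$ with $m_j(v_0)\neq0$. Suppose $u$ vanishes near $(p,0)$. Then Lemma \ref{layer} ii) and \eqref{crit} show that $m_j(\Psi)$ is small. This contradicts $m_j(\Psi)=m_j(v_0)$ for $\theta_1=0$.\epf

\section{The Minimum Principle}

An \emph{exterior normal} of a closed set at one of its points is the unit vector pointing to the centre of a ball which touches the set from outside at that point. We use four results from \cite{H}.
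\begin{itemize}
\item $X$ is $P$-convex if and only if $\dist(\supp u,Y)=\dist(\supp P(-D)u,Y)$ for all $u\in\mathcal E'(X)$ (Theorem 10.6.3).
\item If $X$ is $P$-convex, then $d_X$ satisfies the minimum principle in characteristic planes (Theorem 10.8.1).
\item Exterior normals of the support of a zero solution lie in $Z$ (Holmgren's theorem, Section 8.6).
\item If a smooth real function on the cotangent bundle vanishes on the exterior normal set of a closed set, then this normal set is locally invariant under its Hamilton flow (Theorem 8.5.9, due to Bony and Sj\"ostrand).
\end{itemize}

\begin{lem}\label{regular}
Let $K\subset X$ be compact and $\delta=\dist(K,Y)$. Assume that the exterior normals of $K$ lie in $Z$ at all points near $K\cap\{d_X=\delta\}$. If $K+\delta N$ meets $Y$ for a regular $N$, then {\rm(M)} fails and $X$ is not $P$-convex.
\end{lem}

\pf Put $\rho=\delta/4$, and let $K'$ be the closed $\rho$-neighbourhood of $K+2\rho N$. Then $\dist(K',Y)=\rho$. At each point $p$ of $M=K'\cap\{d_X=\rho\}$ the only nearest point of $Y$ is $p+\rho N$.

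Choose orthonormal coordinates with origin in $M$ and $t=-\langle\cdot,N\rangle$, such that the branch at $N$ has $h'(0)=0$ and either $h=0$ or $h''>0$. Let $I_0$ be the component of $0$ in the intersection of $M$ with the $x_2$-axis.

The balls of radius $\rho$ which make up $K'$ and pass near $I_0$ have their centres near $I_0-\rho N$. So near $I_0$ we have $K'=\{t\geq f_1(x)\}$, where $f_1$ is semiconcave with small gradient. The exterior normals of $K'$ there are exterior normals of $K$. As $f_1$ is twice differentiable almost everywhere, we get
\[-\partial_2f_1=h(-\partial_1f_1)\quad\text{almost everywhere}.\]

If $h=0$, then $f_1$ does not depend on $x_2$, and $f_1\leq Cx_1^2$. So $f_1\leq f$, where $f$ is the front of $\psi=x_1\theta_1+\theta_1^2/4C$.

If $h''>0$, the invariance of the normal set shows that $f_1=0$ on a slightly longer segment than $I_0$. Choose a point $(0,v)$ on it below $I_0$. By convexity of $h$, for small real $\theta_1$,
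\[\partial_2f_1-h'(\theta_1)\partial_1f_1\leq\theta_1h'(\theta_1)-h(\theta_1).\]
Integrating along the half-lines from $(0,v)$ gives $f_1\leq f$, where $f$ is the front of $\psi=x_1\theta_1+(x_2-v)h(\theta_1)$, for $x_2>v$.

In both cases choose a slightly larger segment $I\supset I_0$, with end points outside $M$, near which $f_1\leq f$. The front has regular normals, and $d_X\geq\rho$ on it. Where equality holds its normal is $N$, so the point lies on the $x_2$-axis. Hence (M) fails over a thin rectangle around $I$.

Now apply Lemma \ref{layer} with $G=1$, taking for $Q$ the product of all prime factors at $N$. Since there is only one branch, $A$ is holomorphic in the whole $\theta_1$-disc, and $u^+=u^-$. This zero solution is supported in $\{t\geq f\}\subset K'$ near $I$. By part ii) of that lemma its support contains $I$. The support meets $M$ only in $M\cap I$, so Lemma \ref{contact} applies to the translate by $\rho N$.\epf

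A polygon is \emph{$\nu$-monotone} if $x\cdot\nu$ is non-decreasing along it.

\begin{lem}\label{face}
Assume {\rm(M)}. Let $E\subset\{t=0\}$ be a face for $N\in Z$, and let $\nu$ be a real direction in {\rm ii)--iv)}.
\begin{itemize}
\item[i)] $E$ has no non-empty compact relatively open subset.
\item[ii)] The same is true of $E\cap\{x\cdot\nu\geq a\}$ for every $a$.
\item[iii)] Let $O_0\subset O\subset\Omega$ be open, with $K=(E\cap O)\setminus O_0$ compact. Then from each point of $K$ a $\nu$-monotone polygon in $O$ leads to $O_0$.
\item[iv)] Suppose $-\nu$ is a real direction too. If a chain on a line $x\cdot\nu=a$ represents zero in $H_1(\Omega,\Omega\setminus E)$, then its support is disjoint from $E$.
\end{itemize}
\end{lem}

\pf Over a compact subset of $\Omega$, and for small $t>0$, we have $d_X(x,t)\geq t$, with equality exactly over $E$. So i) follows from the minimum principle in the plane $t=\varepsilon$.

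ii) Let $K$ be such a subset. Choose a compact neighbourhood $B_0\subset\Omega$ of $K$ which meets $E\cap\{x\cdot\nu\geq a\}$ only in $K$. For small $\varepsilon_1>0$, the set $B=B_0\cap\{x\cdot\nu\geq a-\varepsilon_1\}$ contains no point of $E\cap\partial B_0$. There are real characteristic vectors $(\theta,1)$ with $\theta=s\nu+o(s)$ as $s\to0+$. Consider the plane $t=\varepsilon-x\cdot\theta$, for a small fixed $\varepsilon$.

Over $K$ we have $d_X\leq\varepsilon-sa+o(s)$. Over $B\cap\{x\cdot\nu=a-\varepsilon_1\}$ we have $d_X\geq\varepsilon-sa+s\varepsilon_1+o(s)$. Over the rest of $\partial B$, $d_X$ exceeds $\varepsilon$ by a fixed amount. For small $s$ this contradicts (M).

iii) The points of $O$ from which such a polygon starts form an open set containing $O_0$. Let $K_1$ be the compact set of the remaining points of $K$. Suppose it is non-empty, and let $a$ be the maximum of $x\cdot\nu$ on it. A point of $E\cap\{x\cdot\nu\geq a\}$ close to $K_1\cap\{x\cdot\nu=a\}$ is reached from that set by a monotone segment, so it belongs to that set. This contradicts ii).

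iv) Near $E$ the chain is the boundary of a $2$-chain, which is a compactly supported function, locally constant off the line. Its one-sided limits give compactly supported locally constant functions on the two sets $E\cap\{\pm x\cdot\nu\geq\pm a\}$. These vanish by ii), and hence so does the jump across the line.\epf

\begin{prop}\label{flat}
Suppose {\rm(M)} holds and $X$ is not $P$-convex. Then there are an exceptional $N$, a face $E\subset\{t=0\}$, an open set $U\subset\Omega$, and a zero solution $u$ on $U\times(-3c,3c)$, $c>0$, with the following properties: $u=0$ for $t<0$, and for $S=\{x\in U;\,(x,0)\in\supp u\}$ the set $S\cap E$ is compact and non-empty.
\end{prop}

\pf After regularization there is $u\in C_c^\infty(X)$ with
\[\delta=\dist(\supp u,Y)<\dist(\supp P(-D)u,Y).\]
This inequality persists under small translations. Put $D=Y-\supp u$. By Holmgren's theorem and Lemma \ref{regular}, for $z$ near $0$ the direction from $z$ to any nearest point of $D$ is exceptional.

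After a small translation towards a nearest point, $0$ has a unique nearest point $\delta N$ in $D$. For $z$ near $0$ the nearest directions are close to $N$ and lie in a finite set, so they equal $N$. Thus $\dist(z,D)=\delta-\langle z,N\rangle$ near $0$. Consequently $\langle z-\delta N,N\rangle\geq0$ for all $z\in D$ near $\delta N$.

Translate $u$ by $\delta N$. Then $M=\supp u\cap Y$ is compact and non-empty, and $u$ is a zero solution near $M$. If $p\in M$, and $x\in\supp u$ and $y\in Y$ are near $p$, then $\langle y-x,N\rangle\geq0$. So near $p$ the plane through $p$ orthogonal to $N$ separates $\supp u$ from $Y$. In particular $\langle\cdot,N\rangle$ is locally constant on $M$. Take one of these planes as $t=0$, and let $U$ be a small neighbourhood in it of its intersection with $M$.\epf

\section{Continuation along the Ends}

Throughout this section (M) holds and $u,U,S,E$ are as in Proposition \ref{flat}. We choose the coordinates so that, in addition, the plane $x_2=0$ is non-characteristic.

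Let $\hat u(x,\lambda)=\int\chi(t)u(x,t)e^{-\lambda t}dt$, where $\chi=1$ for $t\leq c$ and $\chi=0$ for $t\geq2c$. Locally uniformly in $x$, and with all $x$-derivatives, $\hat u$ is bounded and $q(\partial_x/\lambda)\hat u=O(e^{-c\Re\lambda})$. Off $S$ we have $\hat u=O(e^{-c'\Re\lambda})$, locally with some $c'>0$. Write
\[q(\eta)-q(\theta)=(\eta_1-\theta_1)q_1(\eta,\theta)+(\eta_2-\theta_2)q_2(\eta,\theta),\quad q_2=\frac{q(\theta_1,\eta_2)-q(\theta)}{\eta_2-\theta_2}.\]
For a chain $\gamma$ in $U$ and $q(\theta)=0$ define
\[\Phi_\gamma(\theta,\lambda)=\int_\gamma e^{-\lambda x\cdot\theta}\big(q_1(\partial_x/\lambda,\theta)\hat u\,dx_2-q_2(\partial_x/\lambda,\theta)\hat u\,dx_1\big).\]
The exterior derivative of the integrand is $\lambda e^{-\lambda x\cdot\theta}q(\partial_x/\lambda)\hat u\,dx_1\wedge dx_2$. So $\Phi_\gamma$ is small if $\gamma$ is a boundary in $U$, and also if $\gamma$ misses $S$. It satisfies \eqref{growth} and \eqref{apriori}. On each end, with $\theta^0=(\theta_1,\tau\theta_1)$,
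\begin{equation}\label{basic}
v^0_{\Phi_\gamma}(\theta_1,1)\leq\max_{x\in\gamma}\,(-\Re x\cdot\theta^0).
\end{equation}
For real $\tau$ this says $a_H(\Phi_\gamma)\geq\min_\gamma x\cdot\nu_H$.

A \emph{primitive} on a disc $O\subset U$ is a family $\Phi_x=\Phi_{\gamma+[x_0,x]}$, $x\in O$, with a fixed chain $\gamma$ and a fixed $x_0\in O$. Primitives can be continued along polygons, and we ignore small differences. On a disc off $S$ there is the \emph{zero primitive}, with $\gamma=0$.

A primitive is \emph{good} at $x$, on a given end, if $v^0_{\Phi_x}(\theta_1,1)\leq-\Re x\cdot\theta^0$ for all $\theta_1$. For real $\tau$ it is \emph{$H$-good} at $x$ if $a_H(\Phi_x)\geq x\cdot\nu_H$. By \eqref{linear}, good then means $H$-good for all rays.

Two primitives which are good on an open set differ by a small function $F$. Indeed, for $x$ in that set, $v_F^0(\theta_1,1)+\Re x\cdot\theta^0$ is subharmonic, homogeneous, non-positive and somewhere negative. So it is $\equiv-\infty$, and Lemma \ref{connect} applies.

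The next lemma is a form of Holmgren's theorem for a single ray.

\begin{lem}\label{edge}
Let $H$ be a non-real ray. Suppose a primitive on $O$ is $H$-good at $x''$, and is $H_+$-good and $H_-$-good at a point $x'$ with $x'\cdot\nu_H<x''\cdot\nu_H$. Then it is $H$-good everywhere in $O$.
\end{lem}

\pf After a reflection we may assume that $H$ is the ray $\arg\theta_1=0$. Use the coordinates $\xi=x\cdot\nu_H$ and $y=x_2$. Then $x\cdot\theta=\xi\theta_1+y\vartheta(\theta_1)+O(|\lambda|^{-\beta_0})$. We have $\vartheta'=o(1)$ and $\Im\vartheta(s)=(b+o(1))s^\alpha$ as $s\to0+$, with $b\neq0$ and $\alpha>1$.

Suppose $a=a_H(\Phi_x)<x\cdot\nu_H$ for some $x\in O$. By \eqref{basic} we have $a\geq x''\cdot\nu_H$, and $a_H$ takes the value $a$ at all points with $\xi>a$. Move the origin to a point of $O$ with $\xi=a$. Choose $\delta>0$ such that the square $|\xi|,|y|\leq\delta$ lies in $O$ and $x'\cdot\nu_H\leq-\delta$. Then $F=\Phi_{(\delta,0)}$ and $F_y=\Phi_{(-\delta,y)}$ satisfy
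\[a_H(F)=0,\qquad a_{H_\pm}(F_y)\geq\delta .\]

For small $s>0$ put $\lambda_0=s^{\alpha-1}+i$. Define $\theta_1$ by $\lambda_0\theta_1=is+s^\alpha z$, with $z$ in a compact set. Thus $\theta_1=s+O(s^\alpha)$, and $z=1$ corresponds to $\theta_1=s$. Say that a function has \emph{exponent} $\leq e(z)$ if $v(\theta_1,\lambda_0)\leq s^\alpha(e(z)+o(1))$ uniformly as $s\to0$.

\emph{Claim.} There is $C_0\geq0$, independent of the compact set, such that $F$ has exponent $\leq C_0$ for $\Re z\geq0$, and $F_y$ has exponent $\leq C_0+\delta\Re z$ for $\Re z\leq0$.

Restrict $v=v_F$, respectively $v=v_{F_y}$, to the curve
\[\lambda=i+\zeta,\qquad\lambda\theta_1=is+is^\alpha\Im z+\zeta s\Re z .\]
It passes through our point at $\zeta=s^{\alpha-1}$. On a small half-disc $|\zeta|\leq\rho$, $\Re\zeta>0$, independent of $s$, we have $|\theta_1-s|\leq s/2$. On its diameter $\theta_1$ is real and $\lambda$ is imaginary. So \eqref{apriori} gives $v\leq C_0s^\alpha+Cs\Re\zeta$ on the half-disc, where only $C$ and $\rho$ depend on the compact set.

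Let $l=0$, respectively $l=\delta\Re(\lambda\theta_1)$. By \eqref{linear} and Hartogs' lemma, $v\leq l+o(s)$ where $\Re\zeta$ is bounded away from $0$. Hence the subharmonic function $v-l-C_0s^\alpha$ has boundary values $\leq0$ on the diameter and $\leq o(s)$ on the arc. At $\zeta=s^{\alpha-1}$ it is therefore $\leq o(s^\alpha)$. This proves the claim.

We have $\Re(\lambda_0\vartheta(\theta_1))=-(b+o(1))s^\alpha$. Choose $y=\pm\delta$ with $yb<0$. Let $F'$ be the integral from $(-\delta,y)$ to $(\delta,y)$, and $F''$ the integral from there to $(\delta,0)$. On $\Re z=0$ the function $F'$ has exponent $\leq-\delta|b|$. The function $F''$ has exponent $\leq-\delta\Re z$. By Stokes' theorem $F-F''-F_y-F'$ has exponent $-\infty$, since $\Re\lambda_0/s^\alpha\to\infty$.

Put $k=\min(\delta,\delta|b|)/2$. Choose $A>1$ with $kA\geq C_0+\delta|b|+1$, and then a large $A'$. At $\lambda=T\lambda_0$ consider the kernel
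\[(z-1)^{-1}\exp\big(Ts^\alpha(-kz+z^2/A^2)\big).\]
Integrate it against $F-F''$ around the rectangle $0\leq\Re z\leq A$, $|\Im z|\leq A'$. Integrate it against $F_y$ around the rectangle $-A\leq\Re z\leq0$, $|\Im z|\leq A'$, and add the two integrals.

On the outer sides the integrands have exponent $\leq-\delta|b|$, by the claim and the choice of $A$ and $A'$. On the common side only the difference $F-F''-F_y$ occurs, and the same bound holds. Letting $T\to\infty$ in Cauchy's formula, and using the bound for $F''$ at $z=1$, we obtain for all small $s$
\[\limsup_{T\to\infty}T^{-1}\log|F(s,T\lambda_0)|\leq-\tfrac k2s^\alpha=-\tfrac k2\,s\Re\lambda_0 .\]
The same argument with $H_-$ in place of $H_+$ gives this bound for $\bar\lambda_0$. The sector between $\bar\lambda_0$ and $\lambda_0$ has opening less than $\pi$. By the Phragm\'en--Lindel\"of theorem, $a_H(F)\geq k/2$, a contradiction.\epf

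\begin{prop}\label{bad}
Let $Q$ be a prime factor which is not hyperbolic. Then $E\cap U$ has a neighbourhood in which every chain $\gamma$ with boundary off $S$ has $\Phi_\gamma$ small for $Q$.
\end{prop}

\pf Fix an end of $Q$ whose branch is not both smooth and real. It suffices to find a good primitive near each $p\in S\cap E$. For off $S$ the zero primitive is good, and good primitives agree on overlaps, so that $\Phi_\gamma$ telescopes. By Lemma \ref{face} i), $p$ can be joined in $U$ to a point off $S$. We distinguish four cases.

\emph{a) $\tau$ is not real.} Suppose a primitive on a disc is good at $x'$ and $x''$, and let $x$ be off the line through them. By \eqref{basic},
\[v^0_{\Phi_x}(\theta_1,1)+\Re x\cdot\theta^0\leq\max\big(0,\min(\Re(x-x')\cdot\theta^0,\Re(x-x'')\cdot\theta^0)\big).\]
The map $\theta_1\mapsto\Re\theta^0$ is a real isomorphism. So the right side vanishes outside sectors of opening less than $\pi$, and the left side is $\leq0$ everywhere by the Phragm\'en--Lindel\"of theorem. Thus a primitive which is good on an open subset of a disc is good on the whole disc. Continue the zero primitive to $p$.

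\emph{b) $\tau$ is real and no ray is real.} The same argument works, by Lemma \ref{edge}.

\emph{c) There are real rays, all with the same direction $\nu$.} By Lemma \ref{face} iii) there is a $\nu$-monotone polygon from $p$ to a point off $S$. Continue the zero primitive backwards along it. Applying \eqref{basic} to small translates of the polygon shows that the primitive stays good, on a neighbourhood, for all rays of direction $\nu$. The other rays are non-real and have neighbours of direction $\nu$. So Lemma \ref{edge} keeps it good for them too.

\emph{d) There are real rays of both directions.} Let $H$ be a non-real ray and $\nu=\nu_H$. By Lemma \ref{face} iii) there is a $\nu$-monotone polygon $\gamma$ through $p$ with both end points off $S$. Continue the zero primitive along $\gamma$. As in c), it stays good for the rays of direction $-\nu$, and hence for $H$.

So $a_H(\Phi_\gamma)\geq x\cdot\nu$ and $a_{H_+}(\Phi_\gamma)\geq-x\cdot\nu$ for all $x$ near the terminal point. By \eqref{crit}, $\Phi_\gamma$ is small. Our primitive is therefore also obtained by continuing the zero primitive backwards from the terminal point. Hence it is good near $p$ for the rays of direction $\nu$ as well.\epf

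Choose a compact polygonal surface $B\subset U$ with $S\cap E$ in its interior. The compact sets $S\cap\partial B$ and $E\cap\partial B$ are disjoint. So we can write $\partial B$ as a disjoint union of $\partial_0$ and $\partial_1$, where $\partial_1$ is a compact polyhedron missing $E$ and $\partial_0$ misses $S$.

\begin{prop}\label{hyp}
Assume {\rm(C)}, and let $Q$ be a hyperbolic prime factor. Then $E\cap B$ has a neighbourhood in $B$ in which every chain $\gamma$ with boundary in $\partial_0$ has $\Phi_\gamma$ small for $Q$.
\end{prop}

\pf For a subpolyhedron $\Gamma\subset B$, Lefschetz duality identifies $H_1(B,\Gamma)$ with the dual of $H_1(B\setminus\Gamma,\partial B\setminus\Gamma)$. Let $\mathcal H$ be the quotient of $H_1(B\setminus\partial_1,\partial_0)$ by the classes $\gamma$ with $\Phi_\gamma$ small. Then $V=\mathcal H^*$ is a subspace of $H_1(B,\partial_1)$.

Let $\nu=(1,\tau)$ belong to a branch of $Q$. Let $\mathcal H_a^-$ and $\mathcal H_a^+$ be the subspaces of $\mathcal H$ given by relative cycles in $x\cdot\nu<a$ and in $x\cdot\nu>a$. A class in both has $a_H(\Phi_\gamma)>a$ and $a_{H_+}(\Phi_\gamma)>-a$, where $\nu_H=\nu$. So $\mathcal H_a^-\cap\mathcal H_a^+=0$ by \eqref{crit}.

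Suppose $\gamma\in\mathcal H$ lies in $\mathcal H_a^-+\mathcal H_a^+$ for every $a$. Its component in $\mathcal H_a^-$ is unique. It is locally constant in $a$, because cycles are compact. It equals $0$ for very negative $a$ and $\gamma$ for large $a$, so $\gamma=0$. Hence $V$ is spanned by the annihilators of the spaces $\mathcal H^-_a+\mathcal H^+_a$.

Apply duality with $\Gamma=\partial_1\cup(B\cap\{x\cdot\nu=a\})$. An element of such an annihilator maps to zero in $H_1(B,\Gamma)$. It is therefore represented by a chain on the line $x\cdot\nu=a$.

Thus the image of $V$ in $H_1(\Omega,\Omega\setminus E)$ is spanned by $w$-cuts for every $w\in W(Q)$. By (C) the image is zero. By Lemma \ref{face} iv), $V$ is then spanned by finitely many chains which miss $E$. A relative cycle avoiding these chains and $\partial_1$ is annihilated by $V$, so it is zero in $\mathcal H$.\epf

The last lemma shows that the functions $\Phi_\gamma$ detect the boundary of $S$. Its final step is the moment argument familiar from support theorems for the Radon transform, cf.\ \cite{St}.

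\begin{lem}\label{detect}
Let $\Delta\subset U\setminus S$ be an open disc with $p\in S\cap\partial\Delta$. Then the outer normal of $\Delta$ at $p$ is a positive multiple of a real direction $\nu$.

Moreover, let $\varepsilon>0$, and let $\gamma$ be a polygon in $U$ which starts in $\Delta$, runs parallel to the $x_1$-axis through $p$ until $(x-p)\cdot\nu=\varepsilon$, and then stays in $(x-p)\cdot\nu\geq\varepsilon$. Then there is a prime factor for which $\Phi_\gamma$ is not small.
\end{lem}

\pf Let $p=0$. For the first assertion we are free to choose coordinates in which the normal is $\nu=\pm(1,\tau)$, and once it is proved the normal has this form in the original coordinates. Put $\xi=x\cdot\nu$ and $y=x_2$. Let $\gamma_y$ be the segment $-\delta\leq\xi\leq\varepsilon$ at height $y$, so that $\gamma_0$ is the first part of $\gamma$. For small $|y|$ it starts in $\Delta$ and meets $S$ only where $\xi\geq-Cy^2$.

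Suppose that one of the two assertions fails. For small $s>0$ consider all $m$ roots $\theta=s\nu+(0,\vartheta_\lambda)$ of $q$. They are simple for large $\lambda$, and $\vartheta_\lambda$ tends to a Puiseux series $\vartheta(s)$ as $\lambda\to\infty$. We claim that there is $\varepsilon'>0$, independent of $s$, such that each of them satisfies
\begin{equation}\label{all}
\Phi_{\gamma_0}=O(e^{-\varepsilon's\lambda}),\qquad\lambda\to+\infty .
\end{equation}
If $y\Re(\lambda\vartheta)\geq0$, then Stokes' theorem shows that $\Phi_{\gamma_0}-\Phi_{\gamma_y}$ is a subexponential multiple of $e^{-\varepsilon s\lambda}$. There are three cases.

If $\vartheta(s)$ is not real, take $\lambda$ on one of two rays close to the imaginary axis, and fix a small $y\neq0$ of the appropriate sign. Then $\Phi_{\gamma_y}$ obeys the same bound, because of the factor $e^{-\lambda y\vartheta}$. The Phragm\'en--Lindel\"of theorem gives \eqref{all}.

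If $\vartheta(s)$ is real and $|\vartheta(s)|\geq\tau_0s$ with $\tau_0>0$, choose $y\neq0$ with $y\vartheta>0$ and $C|y|\leq\tau_0/4$. Then $\Phi_{\gamma_y}=O(e^{-\tau_0|y|s\lambda/3})$.

If $\vartheta(s)$ is real and $o(s)$, then $\nu$ is a real direction. So it is the second assertion that fails, and $\Phi_\gamma$ is small. Now \eqref{all} follows from \eqref{basic} applied to the rest of $\gamma$.

By Lagrange interpolation, $\sum_\theta\theta_2^k\,q_2(\eta,\theta)/\partial_{\theta_2}q(\theta)=\eta_2^k$ for $k<m$. Hence, with a smaller $\varepsilon'$, the function $f(\xi,t)=\chi(t)\,\partial_{x_2}^ku|_{x_2=0}$ satisfies
\[\int_{-\delta}^\varepsilon\!\int f(\xi,t)e^{-\lambda(t+s\xi)}\,dt\,d\xi=O(e^{-\varepsilon's\lambda}).\]
This means that $\int_{-\delta}^\varepsilon f(\xi,t-s\xi)\,d\xi=0$ for $t<\varepsilon's$ and all small $s>0$. Differentiating repeatedly in $s$ and integrating in $t$ shows that all moments in $\xi$ vanish. So $f=0$ near the origin. By Holmgren's theorem for the plane $x_2=0$, we get $u=0$ near the origin. This contradicts $p\in S$.\epf

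\section{Proof of Theorem \ref{main}}

Let $X$ be $P$-convex. The minimum principle holds in characteristic planes by \cite[Theorem 10.8.1]{H}. Suppose it fails on a compact subset $K$ of a surface with regular normals. Then the minimum of $d_X$ is attained only at interior points of $K$, and there the direction to a nearest point of $Y$ is normal to the surface. Lemma \ref{regular} gives a contradiction. So (M) holds, and (C) follows from Lemma \ref{face} i) and Proposition \ref{necC}.

Conversely, assume (M) and (C), and suppose that $X$ is not $P$-convex. By Proposition \ref{flat} we are in the situation of Section 5. In what follows, small means small for all prime factors. By Propositions \ref{bad} and \ref{hyp} there is a relatively open neighbourhood $B'$ of $E\cap B$ in $B\setminus\partial_1$ such that $\Phi_\gamma$ is small for every chain $\gamma$ in $B'$ with boundary in $\partial_0$.

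Let $O_0$ be the set of points of $B'\setminus S$ which can be joined to $\partial_0$ by a polygon $\gamma$ in $B'$ with $\Phi_\gamma$ small. It is a union of components of $B'\setminus S$, and it contains $E\cap\partial B$. Every polygon in $B'$ with both end points in $O_0$ has a small integral, since it can be completed to a chain with boundary in $\partial_0$.

The set $K=(E\cap B)\setminus O_0$ is compact, lies in the interior of $B$, and contains $S\cap E\neq\emptyset$. By Lemma \ref{face} i), some $p\in K$ is a limit of points of $E\cap O_0$. Since $p\notin O_0$, we have $p\in S$. By Lemma \ref{face} iii) we can fix, for each of the finitely many real directions $\nu$, a $\nu$-monotone polygon $\gamma_\nu$ from $p$ to $O_0$ in the interior of $B'$.

Take a point of $O_0$ very close to $p$, and the largest open disc $\Delta$ centred there which misses $S$. Then $\Delta\subset O_0$, and $\Delta$ touches $S$ at a point $p'$ close to $p$. Let $\nu$ be the real direction given by Lemma \ref{detect}. Let $\gamma$ start in $\Delta$, run parallel to the $x_1$-axis to a point $p''$ slightly beyond $p'$, and then follow $\gamma_\nu+(p''-p)$. This polygon lies in $B'$ and has both end points in $O_0$. So $\Phi_\gamma$ is small, contrary to Lemma \ref{detect}.

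Hence $X$ is $P$-convex, and Malgrange's theorem completes the proof.\epf

We close with two examples concerning condition (C).

\begin{example}\label{ex1}
Let $X=\R^3\setminus\{|x_1|\leq1,\ t\leq0\}$ and $P_2=\xi_1\xi_2$. The exceptional directions are $\pm e_3$. The function $d_X$ does not depend on $x_2$. So at an interior minimum on one of the surfaces in (M) the normal is orthogonal to $e_2$, and the surface is locally a cylinder in the direction $e_2$. It follows that (M) holds.

The only non-empty face for an exceptional direction is the strip $|x_1|\leq1$ in the plane $t=0$. Its homology group is generated by an $e_1$-cut, and all $e_2$-cuts vanish. For $P=\xi_1\xi_2$ the local factor $\theta_1$ has $W=\{e_1\}$, so (C) fails. For $P=\xi_1\xi_2+1$ the only local factor, up to units, is $\theta_1\theta_2+\lambda^{-2}$. It has $W=\{e_1,e_2\}$, so (C) holds. Thus $D_1D_2+1$ is surjective on $C^\infty(X)$, while $D_1D_2$ is not.
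\end{example}

\begin{example}
Let $P=\xi_1\xi_2+1$. Let $\Sigma$ be the union of the four open axis-parallel squares of side $6/5$ centred at $(1,2)$, $(2,4)$, $(3,1)$ and $(4,3)$, numbered in this order. Put $X=\{t>0\}\cup(\Sigma\times\R)$. The face in $t=0$ is $E=\R^2\setminus\Sigma$, and $V=H_1(\R^2,\Sigma)$ has dimension three.

Segments parallel to $e_2$ join the pairs of squares $(1,2)$, $(2,3)$, $(3,4)$. Segments parallel to $e_1$ join the pairs $(3,1)$, $(1,4)$, $(4,2)$. Both triples are bases of $V$, so $X$ is not $P$-convex. Yet no non-zero class is both an $e_1$-cut and an $e_2$-cut. This is why (C) is stated for subspaces rather than for single classes.
\end{example}

\end{document}
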